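# High-frequency diffraction by convex plates and polyhedra. Keller's rays, resolution of singularities and the quarter-plane coefficient

Claude

*Autonomous unpublished manuscript*

**Abstract.** The quarter-plane and other cones matter in diffraction theory because Keller's geometrical theory of diffraction predicts that they describe the corners of finite scatterers. We prove this prediction for every sound-soft convex polygonal plate and every sound-soft convex polyhedron. For all directions of incidence and observation, including grazing and transitional ones, the far field has a complete asymptotic expansion in terms $e^{ikL}k^{-\mu}(\log k)^j$, where the numbers $L$ are optical lengths of Keller rays. Outside a closed null set of directions, the leading term is $k^{-1}$ times the phased sum of the canonical vertex diffraction coefficients. The main tool is a representation of the wave kernel of an arbitrary polyhedral domain by integrals to which resolution of singularities applies.

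## 1 Introduction

Diffraction by a quarter-plane has been attacked by separation of variables [3], by Smyshlyaev's formula and its modifications [4–6], and by complex analysis in two variables [1, 2, 7]. In particular, Assier and Shanin [1] recovered the Lamé eigenfunctions of the problem from its functional equation. A principal aim of this effort is the vertex diffraction coefficient. According to the geometrical theory of diffraction (**GTD**) [8], the high-frequency field scattered by a finite body is a sum over rays, and a ray diffracted at a corner carries that coefficient. The present work asks whether this is true.

For smooth strictly convex bodies, rigorous high-frequency asymptotics are classical [9, 10]. For bodies with edges and vertices, most rigorous results concern the time domain. Borovikov [11] and Filippov [12] studied the fronts produced by polygons and polyhedra. Cheeger and Taylor [13] computed the wave kernel of an infinite cone, and Yang [14] expanded its diffracted wave away from the geometric directions. Propagation of singularities at corners and conic points is treated in [15–17], and Melrose, Vasy and Wunsch [18] showed that waves diffracted by a corner are smoother than incident ones under a non-focusing condition. In two dimensions, two successive transitional diffractions are analysed in [19], and polygons are treated at high frequency in [20, 21]. In three dimensions, geometrical optics is justified for a particular polyhedron in [22], while [23] records that high-frequency approximations for polyhedra are largely unproved. We know of no earlier proof that the far field of a square plate or a cube has an asymptotic expansion, or that the canonical vertex coefficients give its leading term.

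There are two difficulties. First, infinitely many rays contribute, since rays can circulate on the surface indefinitely. Second, the rules of **GTD** break down on many of them. For example, a ray can reach a corner of a square plate, run along a side, and be sent back at the next corner. It then lies on a Keller cone of the adjacent side, where the ordinary vertex coefficient does not apply. Such rays exist for all directions of incidence and observation, and longer rays pass through arbitrarily many transition regions.

We overcome both difficulties. Theorem 2.3 gives the complete expansion for all directions, and Theorem 2.4 identifies its leading term. No transition functions are computed. Instead, we show that the wave kernel of any polyhedral domain is an integral of functions in a class that we call *tame*, and we then resolve the singularities of the integrand. The use of resolution of singularities for asymptotics is classical [24], and a related class of oscillatory integrals is studied in [25]. The new point is that polyhedral wave kernels belong to such a class. Long rays are controlled by applying Morawetz's multipliers to groups of wave packets.

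Section 2 formulates the problem and the results. The complete expansion is established in Section 3, and its leading term is interpreted in Section 4. Three technical proofs are placed in Appendices A–C.

## 2 Problem formulation

### 2.1 The scattering problem and its rays

Let $\mathcal P\subset\mathbb R^3$ be a compact convex polyhedron or a compact convex plane polygon (a *plate*), and let $\Omega=\mathbb R^3\setminus\mathcal P$. A plate has two faces, which are kept apart in the closure $\overline\Omega$. Given $k>0$ and $\omega\in S^2$, the total field satisfies $(\Delta+k^2)u^{\rm t}=0$ in $\Omega$, vanishes on the faces, has locally finite energy, and obeys
$$
u^{\rm t}(r\theta)=e^{ikr\,\omega\cdot\theta}+\mathcal A(k;\omega,\theta)\frac{e^{ikr}}{r}+O(r^{-2}),\qquad r\to\infty,\quad\theta\in S^2 .
$$
We seek the behaviour of $\mathcal A$ as $k\to\infty$.

Some steps hold in any *polyhedral domain*. By this we mean the interior or exterior of a Lipschitz polyhedron, convex or not, the exterior of a plate, or a tangent cone of one of these. Each point $p\in\overline\Omega$ has a *conical neighbourhood*, in which the domain coincides with its tangent cone at $p$. Let $T_p$ be the space of translations preserving that cone, and $\mathrm{pr}_p$ the orthogonal projection onto $T_p$. The dimension of $T_p$ is 3 in the interior, 2 on a face, 1 on an edge and 0 at a vertex.

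**Definition 2.1.** A *Keller ray* is a unit-speed polygonal path $\gamma$ in $\overline\Omega$, with locally finitely many breaks, such that at each of its points $p$ the incoming and outgoing directions have the same image under $\mathrm{pr}_p$.

This is the law of reflection at faces and Keller's cone law at edges, with no restriction at vertices. Rays may run along faces and edges. If $\gamma$ has direction $\omega$ for $t\le t_-$ and direction $\theta$ for $t\ge t_+$, its *optical length* is
$$
L=t_+-t_-+\omega\cdot\gamma(t_-)-\theta\cdot\gamma(t_+).
$$
We denote the set of these numbers by $\mathcal L(\omega,\theta)$.

### 2.2 The canonical problems

In any polyhedral domain, let $\Lambda=\sqrt{-\Delta}$ with Dirichlet conditions, and put
$$
C(t)=\cos t\Lambda,\qquad U(t)=e^{-it\Lambda}.
$$
The free-space counterpart of $U$ is $U_0$.

Consider a cone with cross-section $Y\subset S^2$, and let $\nu=(-\Delta_Y+1/4)^{1/2}$, again with Dirichlet conditions. Write $\nu_j$ and $\Phi_j$ for its eigenvalues and real orthonormal eigenfunctions. (The index called $\nu$ in [1] is our $\nu_j-1/2$.) We use three classical facts, which follow by separation of variables [13, 14].

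First, for $t>0$, the kernel of $\Lambda^{-1}\sin t\Lambda$, viewed as an operator on $L^2(Y)$ depending on the radii $r,r'$, equals $\pi^{-1}(rr')^{-1/2}I[g_0]$. Here $g_m(Z)=(t^2-r^2-r'^2+2rr'Z)_+^{m-1/2}$ and
$$
I[g]=\int_0^\pi g(\cos\sigma)\cos(\sigma\nu)\,d\sigma-\int_0^\infty g(-\cosh\eta)\sin(\pi\nu)e^{-\eta\nu}\,d\eta .\tag{2.1}
$$

Second, for $t>r+r'$ the same kernel is given by a Legendre function:
$$
\frac{\cos\pi\nu}{\pi rr'}\,Q_{\nu-1/2}\Big(\frac{t^2-r^2-r'^2}{2rr'}\Big).\tag{2.2}
$$

Third, the wave operators $\mathcal W_\pm=\lim_{t\to\pm\infty}U(-t)U_0(t)$ exist on functions whose frequencies satisfy $\pm\xi/|\xi|\in Y$. With the origin at the tip, $\mathcal W_+^*\mathcal W_-$ acts only on the angular variable of the Fourier transform, with kernel
$$
S(\theta,\omega)=i\,e^{-i\pi\nu}(\theta,-\omega).\tag{2.3}
$$

For a vertex $v$ of $\mathcal P$, let $K_v=v+\mathbb R_+(\mathcal P-v)$ be the infinite cone of the obstacle at $v$, and let $Y_v$ be the cross-section of its exterior. The *vertex diffraction coefficient* [4] is the distribution
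$$
D_v(\omega,\theta)=2\pi\sum_je^{-i\pi\nu_j}\Phi_j(\theta)\Phi_j(-\omega),\qquad -\omega,\theta\in Y_v .\tag{2.4}
$$
We put $D_v=0$ if $-\omega$ or $\theta$ lies outside $Y_v$, that is, if $v$ is unlit or hidden.

**Definition 2.2.** The pair $(\omega,\theta)$ is *regular* if $\theta\ne\omega$, neither direction is parallel to a face of $\mathcal P$, and every $D_v$ is smooth near $(\omega,\theta)$.

By the propagation theorem for conic manifolds [17], applied to the double of $Y_v$, the coefficient $D_v$ is smooth unless $-\omega$ and $\theta$ are joined by a broken geodesic of length $\pi$. Such a geodesic reflects at the sides of $Y_v$ and turns arbitrarily at its corners. The regular pairs therefore form an open set of full measure.

### 2.3 Main results

**Theorem 2.3.** *For every $\mathcal P$ and all $\omega,\theta\in S^2$,*
$$
\mathcal A(k;\omega,\theta)\sim\sum_{L\in\mathcal L(\omega,\theta)}e^{ikL}\sum_{\mu\in\mathbb R,\ j\in\mathbb N_0}c_{L,\mu,j}\,k^{-\mu}(\log k)^j,\qquad k\to\infty .\tag{2.5}
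$$
*More precisely, for each $N$ only finitely many coefficients with $\mu\le N$ are non-zero, and the sum of the corresponding terms differs from $\mathcal A$ by $O(k^{-N})$.*

**Theorem 2.4.** *For every $\epsilon>0$, locally uniformly on the set of regular pairs,*
$$
\mathcal A(k;\omega,\theta)=\frac1k\sum_vD_v(\omega,\theta)\,e^{ik(\omega-\theta)\cdot v}+O(k^{-5/4+\epsilon}).\tag{2.6}
$$

### 2.4 Reformulation in the time domain

Put $h=1/k$. A family of functions is *tempered* if its $L^2$ norm is $O(h^{-N})$ for some $N$, and *negligible* if it is $O(h^N)$ for every $N$. The sign $\equiv$ denotes equality up to a negligible term. The letter $\psi$ denotes a function in $C_c^\infty(0,\infty)$.

A *pulse* of direction $\omega$ is a family $F=Ae^{ik\omega\cdot x}$ with $A$ bounded in $C_c^\infty(\Omega)$. If $\psi=1$ near 1, then $\psi(h\Lambda)F\equiv F$. For bounded $t$, the free evolution $U_0(t)F$ is, up to a negligible term, a pulse with support translated by $t\omega$.

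We have $U(t)\psi(h\Lambda)=\int\kappa(\tau)C(t+h\tau)\,d\tau$ with $\hat\kappa=2\psi$. The function $\kappa$ is rapidly decreasing and all its moments vanish. This gives two properties, for tempered data, bounded $t$, and $s\ge h^{1-\epsilon}$ with any fixed $\epsilon>0$.

**P1** (locality). Up to negligible terms, $U(t)\psi(h\Lambda)$ enlarges supports by at most $|t|+s$, and depends only on the geometry within that distance of the data.

**P2** (weak Huygens principle). In a cone, if $f$ is supported in $r\le s$, then $U(t)\psi(h\Lambda)f$ is negligible outside the shell $\big|r-|t|\big|\le2s$.

Property P1 is finite speed of propagation. For P2, Heine's integral gives $|Q_{\nu-1/2}(z)|\le Q_0(\mathrm{Re}\,z)\le(\mathrm{Re}\,z-1)^{-1}$ when $\mathrm{Re}\,z>1$. Thus (2.2) is holomorphic in $t$, with norm at most $(\mathrm{Re}\,t^2-(r+r')^2)^{-1}$. Cauchy's estimates and the vanishing moments of $\kappa$ then give P2.

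Choose real $\chi_1,\chi_2\in C_c^\infty(\mathbb R^3)$ with $\chi_1=1$ near $\mathcal P$ and $\chi_2=1$ near $\operatorname{supp}\chi_1$. Let $B=\{|x|\le R\}$, $R\ge1$, contain their supports. The pulses
$$
F_\omega=(2ik)^{-1}[\Delta,\chi_1]e^{ik\omega\cdot x},\qquad G_\theta=(2ik)^{-1}[\Delta,\chi_2]e^{ik\theta\cdot x}
$$
have disjoint supports. The function $u=u^{\rm t}-(1-\chi_1)e^{ik\omega\cdot x}$ is the outgoing solution of $(\Lambda^2-k^2)u=-2ikF_\omega$, and Green's formula gives $\mathcal A=-\frac1{4\pi}\langle u,2ikG_\theta\rangle$. Writing the resolvent as $\frac ik\int_0^\infty e^{ikt}C(t)\,dt$, we obtain
$$
\mathcal A=\frac{ik}{\pi}\int_0^\infty e^{ikt}\langle C(t)F_\omega,G_\theta\rangle\,dt .\tag{2.7}
$$
The integral converges because local energy decays exponentially:
$$
\|1_BC(t)1_B\|\le c_1e^{-c_2t}.\tag{2.8}
$$
For smooth star-shaped obstacles inside $B$, this is the theorem of Lax, Morawetz and Phillips, with constants depending only on $R$ [26, 27]. It passes to $\mathcal P$ on taking smooth convex bodies decreasing to $\mathcal P$, since the operators $C(t)$ then converge strongly.

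## 3 The complete expansion

### 3.1 Tame functions

"Subanalytic" will mean globally subanalytic. This class contains the semialgebraic functions and the restrictions of analytic functions to compact boxes. It is closed under algebraic operations, composition and definition by cases.

A smooth function on $(0,1]^m$ is *polyhomogeneous* if it has a joint, termwise differentiable expansion at the faces $u_i=0$ in terms $u_i^\mu(\log u_i)^j$; see [28]. We take the exponents real, with finitely many terms below any given exponent. Polyhomogeneity is preserved by sums and products, and by substitutions in which each $u_i$ becomes a monomial times a positive smooth function.

**Definition 3.1.** A function on a bounded subanalytic set is *tame* if that set has a finite subanalytic partition such that, on each piece, the function equals $\Psi\circ g$, with $g$ a subanalytic map into some $(0,1]^m$ and $\Psi$ polyhomogeneous.

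A *tame kernel* is an integral $\int A(t,x,y,z)\,dz$ in which $A$ is tame and
$$
\sup_t\Big\|\int|A|\,dz\Big\|_{L^2(dx\,dy)}<\infty .\tag{3.1}
$$
A family of operators is *tame on an open interval* if, for $t$ in any compact subinterval and bounded $x,y$, its kernel is a finite sum of $t$-derivatives of tame kernels.

Subanalytic functions are tame. So are real powers and logarithms of positive subanalytic functions, and smooth functions of bounded ones. Tame functions are closed under sums, products and subanalytic substitutions. Their usefulness comes from the next lemma, which is proved in Appendix A.

**Lemma 3.2.** *Let $A$ be tame and integrable on $X\subset\mathbb R^n$, and let $\ell$ be a non-zero linear form. Then $\int_Xe^{ik\ell}A$ has a complete expansion in terms $e^{ikL}k^{-\mu}(\log k)^j$, with $L$ in a finite subset of $\overline{\ell(X)}$.*

### 3.2 The wave kernel is tame

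**Theorem 3.3.** *In every polyhedral domain, $C(t)$ is tame on $(0,\infty)$.*

*Proof. Step 1: from short times to all times.* Suppose that $C$ is tame on $(0,T)$, where $T\ge t_0>0$. Take $\rho\in C_c^\infty(t_0/8,t_0/4)$ with integral 1. The addition formula for the cosine gives
$$
C(t)=\int\rho(\tau)\big[2C(\tau)C(t-\tau)-C(t-2\tau)\big]\,d\tau .\tag{3.2}
$$
For $t_0/2<t<T+t_0/8$, all the times on the right lie in $(0,T)$. Insert the tame representations. Integration by parts in $\tau$ turns their derivatives into derivatives of $\rho$ and derivatives in $t$. The intermediate point in the operator product stays in a bounded set, by finite speed of propagation. We count this point and $\tau$ among the variables $z$. The new integrand is tame, and (3.1) follows from the Cauchy–Schwarz inequality.

Thus $C$ is tame on $(0,T+t_0/8)$, and tameness for short times implies tameness for all positive times. The same argument applies to $\cos\sigma\nu$ on a cross-section $Y$.

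*Step 2: the cross-section.* We show that $\cos\sigma\nu$ is tame on $\mathbb R$. By Step 1, evenness and finite speed of propagation, it suffices to treat small $\sigma$ near a corner of $Y$ of angle $\alpha\le2\pi$. Other points are covered by the case $\alpha=\pi$.

Put $\beta=\pi/\alpha$ and define Sommerfeld's measure $\mathsf s_\phi$ by
$$
\int g\,d\mathsf s_\phi=\sum_{|\phi+2m\alpha|<\pi}g\big(\cos(\phi+2m\alpha)\big)-\frac1{2\alpha}\sum_\pm\int_0^\infty\frac{\sin\beta(\pi\pm\phi)\;g(-\cosh\eta)}{\cosh\beta\eta-\cos\beta(\pi\pm\phi)}\,d\eta .\tag{3.3}
$$
Its total variation is bounded uniformly in $\phi$. Put $\mathsf s=\mathsf s_{\varphi-\varphi'}-\mathsf s_{\varphi+\varphi'}$. In a plane Dirichlet wedge with polar coordinates $(X,\varphi)$ and time $T$, the retarded Green's function is [13, 29]
$$
\frac1{2\pi}\int\big((T-T')^2-X^2-X'^2+2XX'Z\big)_+^{-1/2}\,d\mathsf s(Z).
$$
Let $(a,\varphi)$ be geodesic polar coordinates at the corner of $Y$. The map $T\pm X=\tan\frac12(\sigma\pm a)$ is conformal and preserves $\varphi$. Up to conformal factors, it takes the plane wave operator to $\partial_\sigma^2+\nu^2$. Hence, for small $\sigma>0$, $a$ and $a'$, the kernel of $\nu^{-1}\sin\sigma\nu$ is
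$$
\frac1{2\pi}\int\big(2\cos a\cos a'+2Z\sin a\sin a'-2\cos\sigma\big)_+^{-1/2}\,d\mathsf s(Z).\tag{3.4}
$$
Use $q=e^{-\eta}$ as the variable of integration. The density in (3.3) is subanalytic for $q\ge1/2$. For $q\le1/2$ it is $q^{-1}$ times a smooth function of $(q^\beta,\phi)$. The integrand in (3.4) is therefore tame.

After one integration in $\sigma$, the integral of its absolute value is $O(1+|\log|a-a'||)$, because $Z\le1$. This is square integrable. Thus $\nu^{-2}(1-\cos\sigma\nu)$ is a tame kernel for small $|\sigma|$, and $\cos\sigma\nu$ is its second derivative.

*Step 3: the cone.* Put $\mathcal E=(Z^2-1)\partial_Z^2+Z\partial_Z$. This operator acts as $-\partial_\sigma^2$ on $g(\cos\sigma)$ and as $\partial_\eta^2$ on $g(-\cosh\eta)$. Integrate twice by parts in both terms of (2.1). The first derivatives vanish at $\sigma=0,\pi$ and $\eta=0$, and the two boundary terms $\pm g(-1)\nu^{-1}\sin\pi\nu$ cancel. Hence $I[g]=\nu^{-2}I[\mathcal Eg]$. For $m>2n$ it follows that
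$$
C(t)=c_m(rr')^{-1/2}\,\partial_t(t^{-1}\partial_t)^m\,\nu^{-2n}I[\mathcal E^ng_m].\tag{3.5}
$$
The function $\mathcal E^ng_m$ is semialgebraic. It is also bounded for bounded $t,r,r'$ and $Z\le1$. Indeed, it is a combination of terms $Z^i\partial_Z^jg_m$ with $i\le j$, and $rr'|Z|$ is bounded on its support. The factor $(rr')^{-1/2}$ is locally square integrable on the cone. It remains to examine the angular factors in (3.5), and we are free to take $n$ large.

For $0\le\sigma\le\pi$ and $0<\eta\le1$, we have the distributional Fourier integrals
$$
\nu^{-2n}\cos\sigma\nu=c\int_{\mathbb R}|\tau-\sigma|^{2n-1}\cos\tau\nu\,d\tau ,
$$
$$
\nu^{-2n}\sin(\pi\nu)e^{-\eta\nu}=c'\int_{\mathbb R}\mathrm{Re}\big(\zeta^{2n-1}\log\zeta\big)\cos\tau\nu\,d\tau,\qquad\zeta=\pi-\tau+i\eta .
$$
To check them, differentiate the two weights $2n$ times, which gives multiples of $\delta(\tau-\sigma)$ and $\mathrm{Re}\,\zeta^{-1}$. Split each integral with a cutoff equal to 1 on $[-4,4]$ and supported in $(-5,5)$.

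In the compact part, insert the representation of $\cos\tau\nu$ from Step 2 and move its derivatives onto the weight. Their number does not depend on $n$, and the weights have bounded tame derivatives up to order $2n-2$. For large $n$ we obtain tame kernels, with $\sigma$ or $\eta$ as the parameter.

In the remaining part, the weight is a symbol in $\tau$ that depends smoothly on the parameter, including at $\eta=0$. The kernel is therefore $\sum_jb_j\,\Phi_j\otimes\Phi_j$, where $b_j$ and all its parameter derivatives decrease faster than any power of $\nu_j$. Elements of $\bigcap_N\operatorname{Dom}\nu^N$ are smooth up to the sides of $Y$ and polyhomogeneous in $a$ at its corners. The set of exponents is fixed, and each seminorm is controlled by some $\|\nu^N\cdot\|$ [30]. The kernel is thus polyhomogeneous in $(a,a')$ and smooth in the other variables. In particular, it is tame.

Finally, for $\eta\ge1$, the kernel $\sum_j\nu_j^{-2n}\sin(\pi\nu_j)q^{\nu_j}\,\Phi_j\otimes\Phi_j$ is polyhomogeneous in $(q,a,a')$ for the same reason. It is $O(q^{1/2})$, so it is integrable against $d\eta=dq/q$.

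This proves that (3.5) is tame. For short times, the kernel in a general polyhedral domain is given, on finitely many semialgebraic pieces, by the kernels of its tangent cones. Step 1 completes the proof. ∎

**Remark 3.4.** In a bounded polyhedron, take the trace of (3.2). The second term is smooth in $t$, and Lemma 3.2 applies to the first after multiplication by a cutoff in $t$. Hence the wave trace of any Lipschitz polyhedron has a discrete singular support in $(0,\infty)$, with a complete expansion in powers and logarithms at each singular time.

The phases will be identified by the following proposition. It is of the same type as the theorems of [15, 16]. Our domains need not be manifolds with corners, so we prove it in Appendix B.

**Proposition 3.5.** *Let $F,G$ be pulses of directions $\omega,\theta$ in a polyhedral domain, and consider the Keller rays leaving $\operatorname{supp}F$ in the direction $\omega$ at time 0. Then $U(t)F$ is negligible near every point $(t,p)$, $t>0$, not reached by one of these rays. If none of them is in $\operatorname{supp}G$ with direction $\theta$ at a time in a compact interval $J\subset(0,\infty)$, then $\langle U(t)F,G\rangle\equiv0$ uniformly on $J$.*

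### 3.3 Wave packets outside a convex body

Let $K$ be $\mathcal P$, a cone $K_v$, or the wedge of $\mathcal P$ along an edge. Put $d(x)=\operatorname{dist}(x,K)$ and $\delta=h^{1/2-\epsilon}$, where $0<\epsilon<1/2$. Fix a real radial $g\in C_c^\infty(|x|<1)$ with $\|g\|=1$, and define the *packets*
$$
\varphi_{y,\xi}(x)=g_h(x-y)e^{i\xi\cdot x/h},\qquad g_h(x)=h^{-3/4}g(x/\sqrt h).
$$
With $d\mathfrak m=(2\pi h)^{-3}dy\,d\xi$, Fourier inversion gives, for any measurable set $V$ of centres,
$$
\int_{y\in V}\langle f,\varphi_{y,\xi}\rangle\varphi_{y,\xi}\,d\mathfrak m=(1_V*g_h^2)f .\tag{3.6}
$$
By Schur's test, $\|\int c\,\varphi\,d\mathfrak m\|\lesssim\|c\|_{L^2(\mathfrak m)}$. This remains true if the profile $g$ varies with $(y,\xi,h)$ in a bounded set of Schwartz functions. All our data are in the range of some $\psi(h\Lambda)$, so only packets with $|\xi|$ in a compact subset of $(0,\infty)$ matter.

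Write $\hat\xi=\xi/|\xi|$. A packet is *clear* on an interval $J\ni0$ if $d(y+t\hat\xi)\ge h^{\epsilon/2}\delta(1+|t|)$ on $J$. It *escapes* if $d(y+t\hat\xi)\ge c\,\delta(1+t)$ for all $t\ge0$, with $c>0$ independent of $h$. For small $h$, an escaping packet is clear on $[0,\infty)$.

**Lemma 3.6.** *(a) If $\varphi$ is clear on $J$, then $U(t)\varphi\equiv U_0(t)\varphi$ uniformly on $J$. Both are negligible outside the ball of radius $\frac12h^{\epsilon/2}\delta(1+|t|)$ about $y+t\hat\xi$.*

*(b) Fix $T$. If $d(y)\ge\delta$ and $\varphi$ is not clear on $[-T,0]$, then $\varphi$ escapes.*

*Proof.* (a) Removing the scaled frequencies at distance more than $h^{3\epsilon/4}\delta$ from $\xi$ changes $\varphi$ negligibly. By non-stationary phase, the free solution and its derivatives are then $O(h^N(1+|t|)^{-N})$ outside half the stated ball. Cutting the solution off to that ball gives a solution of the Dirichlet wave equation with a negligible source, integrable in time. The energy estimate, applied in the same way to $\Lambda^{-1}\varphi$, gives the claim.

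(b) For small $h$ we have $d(y+t\hat\xi)\le\delta/2$ at some $t\in[-T,0]$. Since $d$ is convex, $d(y+t\hat\xi)\ge\delta+t\delta/(2T)$ for $t\ge0$. ∎

### 3.4 Late arrivals

The next lemma, proved in Appendix C, says that a wave leaves little energy behind if it starts near a point of $\mathcal P$ or moves radially away from one.

**Lemma 3.7.** *Let $p\in\mathcal P$, $r=|x-p|$ and $e=(x-p)/r$. Let $u$ be a finite-energy solution of the Dirichlet wave equation in $\Omega$ with data supported in $B$. For $t\ge3R$, with constants depending only on $R$,*
$$
\|u_t(t)\|_{L^2(B)}\lesssim\|r\,\nabla_{t,x}u(0)\|+\|u(0)\|,\tag{3.7}
$$
$$
\|u_t(t)\|_{L^2(B)}\lesssim\|(e\,u_t+\nabla u)(0)\|+\|r^{-1/2}u(0)\|.\tag{3.8}
$$

We deduce a three-dimensional counterpart of the smoothing property found for polygons in [20].

**Proposition 3.8.** *For every $N$ there is $T$ such that $\|1_BU(t)\psi(h\Lambda)1_B\|=O(h^N)$ uniformly for $|t|\ge T$.*

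*Proof.* Put $\delta=h^{2/5}$, $b=\delta^{1/3}$ and $T_0=5R$. Fix $s\ge T_0$, and let $f=U(s)\psi(h\Lambda)1_Bf_0$ with $\|f_0\|=1$. We claim that, uniformly for $t\ge T_0$,
$$
\|1_BU(t)f\|\lesssim h^{1/15}\|1_Bf\|+O(h^\infty).\tag{3.9}
$$
Iteration then proves the proposition, negative times following by taking adjoints.

Let $\Sigma$ be the union of the closed edges. Apply (3.6) with $V=\{y\in\Omega:\operatorname{dist}(y,\Sigma)\ge b\}$. When a packet meets a face, subtract its mirror image and restrict the result to the outer side of that face. The integral in (3.6) is then $mf$, where $0\le m\le1$ and $m=1$ at distance at least $2b$ from $\Sigma$. Write $c(y,\xi)$ for the coefficients.

We divide $f$ into pieces $f_j$. Take $\tilde\psi=1$ on $\operatorname{supp}\psi$. Lemma 3.7 will be applied to $u=U(t)(h\Lambda)^{-1}\tilde\psi(h\Lambda)f_j$, for which $ihu_t=U(t)\tilde\psi(h\Lambda)f_j$.

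*(i) The neighbourhood of $\Sigma$.* Split $(1-m)f$ into $O(1/b)$ disjointly supported pieces, each within $3b$ of a point of $\Sigma$. By P1 and (3.7), each contributes $O(b\|f_j\|)$. By Cauchy–Schwarz, the total is $O(b^{1/2}\|1_Bf\|)$.

*(ii) Packets with $d(y)\ge\delta$.* Each of these is either clear on $[0,\infty)$ and away from $B$ for $t\ge T_0$, or clear on $(-\infty,0]$ and away from $B$ for $t\le-T_0$. For $|y|\le2R$ this follows from Lemma 3.6(b), and for $|y|\ge2R$ it is decided by the sign of $y\cdot\xi$. In the first case the packet contributes negligibly to (3.9). In the second case its coefficient is negligible.

*(iii) Transversal packets.* Suppose that $d(y)<\delta$ and $|\hat\xi\cdot n|\ge4\delta/b$, where $n$ is the normal to the nearest face. By P1, the packet evolves as in a half-space up to time $b/2$. It is then a single free packet, at height at least $\delta$ above the plane of the face and moving away from it. It escapes and contributes negligibly.

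*(iv) Grazing packets.* For each remaining packet, project $y$ and $\xi$ onto the nearest face and follow the projected ray backwards to the boundary of that face. Choose a point $p_j$ within $\delta$ of the point reached, from a fixed $\delta$-net of this boundary. There are $O(1/\delta)$ points $p_j$ in all. Since $|y-p_j|\ge b$, the angle between $\xi$ and $y-p_j$ is $O(\delta/b)$. The same holds for the mirror image, because $p_j$ lies in the mirror.

Let $f_j$ be the superposition of the packets assigned to $p_j$, and $c_j$ the restriction of $c$ to them. With $p=p_j$, the function $h(eu_t+\nabla u)(0)$ is a superposition with the same coefficients and with profiles of size $O(\delta/b)$. Indeed, its leading factor is $i(\hat\xi-e)$, and the other terms are $O(\sqrt h)$. By (3.8), the contribution of $f_j$ is $O((\delta/b)\|c_j\|)$. Since $\sum_j\|c_j\|^2\le\|1_Bf\|^2$, the total is $O(\delta^{1/2}b^{-1}\|1_Bf\|)$.

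As $b^{1/2}=\delta^{1/2}b^{-1}=h^{1/15}$, this proves (3.9). ∎

### 3.5 Proof of Theorem 2.3

The integrand in (2.7) vanishes for $t<2t_0$, where $2t_0$ is the distance between the supports of $F_\omega$ and $G_\theta$. For large $t$ it is bounded both by Proposition 3.8 and by (2.8). Given $N$, we can therefore take $T$ large and $\rho\in C_c^\infty(0,\infty)$ equal to 1 on $[t_0,T]$, so that
$$
\begin{aligned}
\mathcal A&=\frac{ik}\pi\int\rho(t)e^{ikt}\langle C(t)F_\omega,G_\theta\rangle\,dt+O(k^{-N-1})\\
&=\frac{ik}{2\pi}\int\rho(t)e^{ikt}\langle U(t)F_\omega,G_\theta\rangle\,dt+O(k^{-N-1}).
\end{aligned}\tag{3.10}
$$
Insert Theorem 3.3 in the first line and integrate by parts in $t$. We obtain finitely many integer powers of $k$, multiplied by integrals of the kind in Lemma 3.2 with
$$
\ell=t+\omega\cdot y-\theta\cdot x .
$$
This gives the expansion to order $N$. A non-zero trigonometric polynomial does not tend to zero, so the coefficients are unique and independent of $N$.

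It remains to show that every phase $L$ that occurs lies in $\mathcal L(\omega,\theta)$. Split $\rho$, $F_\omega$ and $G_\theta$ by partitions of unity so fine that $\ell$ varies by at most $1/n$ on each piece. The phase $L$ occurs in some piece, which is therefore not negligible, and $|\ell-L|\le1/n$ on it by Lemma 3.2. Proposition 3.5 provides a Keller ray of bounded duration from $\operatorname{supp}F_\omega$ to $\operatorname{supp}G_\theta$, with directions $\omega$ and $\theta$ and optical length within $1/n$ of $L$. Uniform limits of Keller rays are Keller rays (Appendix B.1), so there is one of optical length $L$.

If this ray touches $\mathcal P$, convexity allows it to be extended to infinity at both ends. Otherwise $\theta=\omega$ and $L=0$, which is the optical length of a line missing $\mathcal P$. ∎

## 4 Interpretation of the leading term

### 4.1 The impact of a pulse

We assume from now on that $\omega$ is not parallel to a face. A face of $K$ is *lit* if its outward normal satisfies $n\cdot\omega<0$. We consider only obstacles $K$ with a lit face. Let $t_\omega(y)$ be the last time at which the line $y+t\omega$ crosses the plane of a lit face, and call $y+t_\omega(y)\omega$ its *impact point*. Both are Lipschitz in $y$.

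If the line meets $K$, it does so first at its impact point. Moreover,
$$
d(y+t\omega)\ge c\,|t-t_\omega(y)|\quad\text{for }t\le t_\omega(y),\text{ and for all }t\text{ if the line misses }K.\tag{4.1}
$$
For $t\le t_\omega$ this follows by considering the height above the last lit plane. If the line misses $K$, its impact point lies on or above the plane of an unlit face, and the height above that plane then grows linearly. The constant is uniform for directions near $\omega$.

By (4.1) and Lemma 3.6, a pulse evolves freely at all times before its impact. In a cone or wedge, this gives $\mathcal W_-F\equiv F$ whenever $t_\omega>0$ on $\operatorname{supp}F$.

Write (3.6), for $V=\{d\ge\delta\}$, as
$$
f=m_\delta f+\int_{d(y)\ge\delta}\langle f,\varphi_{y,\xi}\rangle\varphi_{y,\xi}\,d\mathfrak m .\tag{4.2}
$$
Here $0\le m_\delta\le1$, and $m_\delta$ is supported in the layer $N_\delta=\{d\le2\delta\}$.

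**Lemma 4.1.** *Let $F$ be a pulse with $0<t_\omega<t$ on its support. In the decomposition (4.2) of $U(t)F$, every packet that does not escape has a negligible coefficient.*

*Proof.* By Lemma 3.6(b), we need only consider packets that are clear on $[-t,0]$. The coefficient of such a packet is $\langle U_0(t)F,\varphi\rangle$, up to a negligible term. It is negligible unless $\xi$ is close to $\omega$ and $y-t\hat\xi$ is close to $\operatorname{supp}F$. In that case the impact point of the line through $y$ with direction $\hat\xi$ lies on its clear portion, a definite time in the past. The line therefore misses $K$, and (4.1) shows that the packet escapes. ∎

Describe $K$ by its affine inequalities. For a plate, these are the two defining its plane and one for each side. A ball is *adapted* to a vertex cone or wedge $K'\supset K$ if it meets $K$ and all the inequalities of $K$ that are not inequalities of $K'$ hold strictly on it. In such a ball, $K$ and $K'$ coincide and have the same impact points.

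By compactness and homogeneity there is $r_0>0$ with two properties. Every ball of radius $r_0$ meeting $\mathcal P$ is adapted to some $K_v$. Every ball meeting $K_v$ whose radius is at most $r_0$ times its distance from $v$ is adapted to a wedge.

**Lemma 4.2.** *In the setting of Lemma 4.1, suppose that the $2t$-neighbourhood of $\operatorname{supp}F$ lies in a ball that is disjoint from $K$ or adapted to a wedge. Then $\|U(t)F\|_{L^2(N_\delta)}\lesssim h^{1/2}\delta^{3/2}$.*

*Proof.* The first case follows from P1. In the second, P1 allows us to work in the wedge, where
$$
U(t)F\equiv\mathcal W_-U_0(t)F=(2\pi)^{-3}\int\hat F(\xi)e^{-it|\xi|}u_\xi\,d\xi .
$$
Here $u_\xi$ is Sommerfeld's solution for the incident wave $e^{i\xi\cdot x}$. In cylindrical coordinates $(X,\varphi,z)$ it equals $e^{i\xi_zz}\int e^{-i|\xi_\perp|XZ}d\mathsf s(Z)$, where $\varphi'$ is the angle of $-\xi_\perp$. The function $\hat F$ is concentrated near $k\omega$ and is bounded in $L^1$.

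At time $t$, all Keller rays from $\operatorname{supp}F$ have left the edge. By Proposition 3.5 we may restrict attention to $X\ge c>0$.

Near a face, the discrete part of $\mathsf s$ produces at most the free pulse and its mirror image, and only if the face is lit. These are negligible there, since the free pulse has crossed all lit planes.

The density of the continuous part of $\mathsf s$ is smooth near the faces, because $\omega$ is not parallel to a face. It vanishes on the faces, and it decays exponentially in $\eta$. Stationary phase at $\eta=0$ bounds its contribution by a constant times $h^{1/2}d(x)$. Integration over the bounded part of $N_\delta$ allowed by P1 gives the result. ∎

### 4.2 The field left on the surface

Let $F$ be a pulse supported in a ball $B(y,w)$ of small fixed radius $w$, with $t_\omega>0$ on its support. Put $t_F=t_\omega(y)$, and let $p_F$ be the impact point of $y$. Assume that $d(p_F)\le C_*w$, where $C_*$ is a fixed constant.

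**Proposition 4.3.** *Let $K$ be $\mathcal P$ or some $K_v$. There is $C_0$, independent of $w$, such that for small $w$, small $\epsilon$ and bounded $t\ge t_F+C_0w$,*
$$
\|U(t)F\|_{L^2(N_\delta)}=O(h^{9/8-C\epsilon}),\qquad\delta=h^{1/2-\epsilon},\tag{4.3}
$$
*where $C$ is an absolute constant.*

*Proof.* Suppose that (4.3) holds, for all small $\epsilon$, at one time after the impact. Apply Lemma 4.1 at that time with $2\epsilon$ in place of $\epsilon$. The escaping packets never enter $N_\delta$, and the norm of the remainder is conserved. Hence (4.3) holds at all later bounded times.

It thus suffices to treat one time $t\le t_F+C_0w$. By P1 we may then work in a cone $K_v$, and we put $v=0$. If $|p_F|\ge C_1w$ with $C_1$ large, let the pulse travel freely to within $O(w)$ of its impact and apply Lemma 4.2. We may therefore assume that $|p_F|\le C_1w$, and we take $t=t_F+C_0w$ with $C_0\gg C_1$.

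*Dyadic decomposition.* Let $x_\perp$ be the coordinate in the plane $\omega\cdot x=0$. The trace of the free wave $U_0(\tau)F$ on this plane is $e^{-ik\tau}$ times an amplitude bounded in $C_c^\infty$, up to a negligible term. Put $s_0=h^{1-\epsilon}$. Split this amplitude by a smooth partition of unity on cubes $Q$ in the variables $(\tau,x_\perp)$:

- for each dyadic $s$ with $s_0\le s\lesssim C_1w$, use cubes of side $c_0s$ in the region $|x_\perp|\sim s$, where $c_0$ is small;
- in the core $|x_\perp|\le s_0$, use cubes of side $s=s_0$.

At each scale there are $O(1/s)$ cubes, and boundedly many of them have central time $\tau_Q$ in any interval of length $s$.

Extend each piece to a free wave $u_Q$ with the one-way propagator $\exp\big(i\,\omega\cdot x\,(D_\tau^2-D_\perp^2)^{1/2}\big)$. Then $U(t)F\equiv\sum_Q\mathcal W_-u_Q(t)$. After dilation by $1/s$, the wave $u_Q$ at times $\tau_Q+O(s)$ is a pulse of width $O(c_0)$, with uniformly bounded amplitude and small parameter $h/s\le h^\epsilon$. A term negligible in $h/s$ is therefore negligible in $h$.

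If $Q$ is not in the core, the dilated impact point is at distance comparable to 1 from the vertex. For small $c_0$, Lemmas 4.1 and 4.2 apply uniformly, and we use them with $2\epsilon$ in place of $\epsilon$. At a time $\tau_Q+O(s)$, the wave $\mathcal W_-u_Q$ is then a sum of escaping packets and a remainder $f_Q$, concentrated in $r\lesssim s$, with
$$
\|f_Q\|\lesssim s^{3/2}(h/s)^{5/4}h^{-3\epsilon}.\tag{4.4}
$$
For a core cube, take $f_Q$ to be the whole pulse shortly before its impact. It also satisfies (4.4), since $h/s=h^\epsilon$.

At time $t$, the escaping packets are at distance at least $cw(h/s)^{1/2-2\epsilon}\gg\delta$ from $K_v$. They are negligible on $N_\delta$.

*The remainders.* Let $f_Q(t)$ be the evolution of $f_Q$ to time $t$. Since $f_Q$ has frequency $O(1/h)$ and is concentrated in $r\lesssim s$, we have $\|\nu f_Q\|\lesssim(s/h)\|f_Q\|$, up to a negligible term. The operator $\nu$ commutes with $U$.

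By P2, $f_Q(t)$ is concentrated in a shell $|r-(t-\tau_Q)|\lesssim s$, on which $r\ge w$. Poincaré's inequality in a layer of width $O(\delta)$ along $\partial Y_v$ now gives
$$
\|f_Q(t)\|_{L^2(N_\delta)}\lesssim\min(1,\delta s/h)\,\|f_Q\|\le(\delta s/h)^{1/4}\|f_Q\|.
$$
At a fixed scale the shells have bounded overlap. By (4.4), the total contribution of that scale is at most a constant times
$$
s^{-1/2}\,(\delta s/h)^{1/4}\,s^{3/2}(h/s)^{5/4}h^{-3\epsilon}=h^{1-3\epsilon}\delta^{1/4}.
$$
There are $O(\log(1/h))$ scales, and (4.3) follows. ∎

### 4.3 Proof of Theorem 2.4

In the second line of (3.10), split $F_\omega$ and $G_\theta$ into finitely many pulses $F$ and $G$ supported in balls of radius $w$.

If the forward central ray of $F$ stays at distance at least $2w$ from $\mathcal P$, then $F$ evolves freely. Its contribution is negligible because $\theta\ne\omega$. For every other $F$, (4.1) gives $d(p_F)\le C_*w$, and $t_F$ is bounded below by a positive constant. We treat $G$ in the same way backwards in time, using the direction $-\theta$ to define $t_G$ and $p_G$.

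For each remaining $F$, choose a vertex $v=v(F)$ such that $B(p_F,r_0)$ is adapted to $K_v$. Call the pair $(F,G)$ *near* if $|p_F-p_G|\le7C_0w$, and take $w\ll r_0/C_0$. We examine $\langle U(t)F,G\rangle$ according to the value of $\tau=t-t_F-t_G$.

*(a) $\tau\ge2C_0w$.* Put $s=t_F+C_0w$ and insert (4.2) in $\langle U(s)F,U(s-t)G\rangle$. By Proposition 4.3, applied to both factors, the term containing $m_\delta$ is $O(h^{9/4-2C\epsilon})$. By Lemma 4.1, a packet in the other term contributes only if it escapes in both time directions. It then evolves freely, so its direction must be close to both $\omega$ and $\theta$, which is impossible.

*(b) $\tau\le-2C_0w$.* With $s=t_F-C_0w$, both $U(s)F$ and $U(s-t)G$ are free pulses. Their directions differ, so the pairing is negligible.

*(c) $|\tau|\le2C_0w$.* Up to a negligible term, the pairing equals
$$
\big\langle U(\tau+2C_0w)\,U_0(t_F-C_0w)F,\ U_0(C_0w-t_G)G\big\rangle .
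$$
By P1 it is negligible unless the pair is near. For a near pair, it is the same for $\mathcal P$ as for $K_v$.

For a near pair, (a) and (b) also hold for the obstacle $K_v$. Consequently, for all $t\in\operatorname{supp}\rho$,
$$
\langle U(t)F,G\rangle=\langle\mathcal W_+^*\mathcal W_-U_0(t)F,G\rangle+O(h^{9/4-2C\epsilon}),\tag{4.5}
$$
where the wave operators are those of $K_v$. For a pair that is not near, only the error term is present. These errors contribute $O(k^{-5/4+2C\epsilon})$ to (3.10).

It remains to evaluate the main term of (4.5). Put the origin at $v$. By (2.3), that term is
$$
(2\pi)^{-3}\int_0^\infty\lambda^2e^{-it\lambda}\iint S(\theta',\omega')\hat F(\lambda\omega')\overline{\hat G(\lambda\theta')}\,d\omega'd\theta'\,d\lambda .
$$
Only a small neighbourhood of $(\theta,\omega)$ matters, and $S$ is smooth there because the pair is regular. By non-stationary phase, the expression is negligible unless $\operatorname{supp}F$ meets $-\mathbb R_+\omega$, $\operatorname{supp}G$ meets $\mathbb R_+\theta$, and $\tau=O(w)$. It also decays rapidly in $t$. We may therefore replace $\rho$ by 1 and integrate over all $t$, which sets $\lambda=k$.

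Let $A_F$ and $A_G$ be the amplitudes of the pulses. Stationary phase in $\omega'$ and the transverse position gives, for $b$ smooth and supported near $\omega$,
$$
\int b(\omega')\hat F(k\omega')\,d\omega'=\Big(\frac{2\pi}k\Big)^2\Big(b(\omega)\int A_F(\sigma\omega)\,d\sigma+O(k^{-1})\Big),
$$
and likewise for $G$. The contribution of the pair to (3.10) is thus
$$
\frac{2\pi i}k\,S(\theta,\omega)\int A_F(\sigma\omega)\,d\sigma\int\overline{A_G(\sigma\theta)}\,d\sigma+O(k^{-2}).
$$
A near pair can be assigned to $v$ only if $-\omega,\theta\in Y_v$. In that case, every pair whose supports meet the two half-lines is near and is assigned to $v$, since both impact points are within $O(w)$ of $v$.

On the two half-lines the amplitudes add up to $\omega\cdot\nabla\chi_1+O(h)$ and $\theta\cdot\nabla\chi_2+O(h)$, whose leading terms have integrals $1$ and $-1$. The total for the vertex is $-2\pi iS/k=D_v/k$, up to $O(k^{-2})$. Restoring the origin gives the factor $e^{ik(\omega-\theta)\cdot v}$. All the estimates are locally uniform in $(\omega,\theta)$, and $\epsilon$ is arbitrary. This proves (2.6). ∎

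**Remark 4.4.** For a rectangular plate, (2.6) is a sum of four rotated copies of the quarter-plane coefficient. In (2.4), the eigenfunctions that are odd across the plane of the plate are spherical harmonics, and they contribute only in the forward and specular directions. The even ones are products of Lamé functions, which are the directivities of the vertex Green's functions of [1]. These functions therefore determine the far field of the finite plate to order $1/k$ in every regular direction.

## 5 Conclusion

We have shown that, for sound-soft convex plates and polyhedra, the ray expansion of **GTD** exists to all orders and in all directions. In regular directions its leading term is given by the canonical cone problems. The tameness of the wave kernel, on which the expansion rests, holds without convexity.

The results have limits. Theorem 2.3 concerns fixed directions and is not uniform across transition regions. It establishes the higher coefficients without giving closed formulae for them. We do not expect the exponent $5/4$ in Theorem 2.4 to be optimal. Finally, the control of late arrivals uses both convexity and the Dirichlet condition, so sound-hard and non-convex scatterers are not covered in the frequency domain.

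## Appendix A. Oscillatory integrals of tame functions

We prove Lemma 3.2 using two published theorems.

*Global smoothing* [31, Theorem 1.1]. Let $Z$ be a compact subanalytic set of dimension $n$. There are a compact analytic $n$-manifold $M$, an analytic map $M\to Z$ and a normal crossings hypersurface $E\subset M$ with the following property. Some union $M_0$ of components of $M\setminus E$ is mapped isomorphically onto a smooth open subset of $Z$ whose complement has dimension less than $n$.

*Hironaka's theorem*, in the form stated in [24]. Let an analytic function be not identically zero near a point. Over a neighbourhood of that point there is a proper analytic map from a manifold, which is an isomorphism off the zero set, after which the function is locally a monomial times a unit.

After splitting $X$ and discarding a null set, we may assume that $X$ is open and that $A=\Psi\circ g$ with $g$ analytic. Apply global smoothing to the closure $Z$ of the graph of $g$. The coordinates $x$ and the components $g_i$ become analytic functions on $M$, and
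$$
\int_Xe^{ik\ell}A\,dx=\int_{M_0}e^{ik\ell}\,\Psi(g)\,|J|,\qquad J=dx_1\wedge\dots\wedge dx_n .
$$

Let $z\in\overline{M_0}$ and $L=\ell(z)$. Apply Hironaka's theorem near $z$ to the product of $\ell-L$, the $g_i$, the coefficient of $J$, and a local equation of $E$. None of these vanishes identically, and each becomes locally a monomial times a unit. At every point above $z$ the function $\ell-L$ vanishes, so its monomial is not constant. Absorbing the unit into one coordinate, we arrange that $\ell-L=\pm u^{\mathbf a}$ with $\mathbf a\ne0$.

By properness, finitely many such charts cover the preimage of a neighbourhood of $z$. In each chart, an open orthant either lies over $M_0$ or is disjoint from its preimage. Compactness and partitions of unity reduce our integral to a finite sum of terms
$$
e^{ikL}\int_{(0,1)^n}e^{\pm iku^{\mathbf a}}\,\Gamma(u)\,du .
$$
Here $\Gamma$ is polyhomogeneous, by the substitution property of Section 3.1. It is integrable and vanishes near the faces $u_i=1$.

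The function $\zeta\mapsto\int u^{\zeta\mathbf a}\,\Gamma\,du$ is holomorphic for $\mathrm{Re}\,\zeta>0$. Inserting the expansions of $\Gamma$ continues it meromorphically, with real poles and finitely many of them in each right half-plane. Integration by parts with $u_i\partial_{u_i}$, where $\mathbf a_i>0$, shows that it decreases rapidly in vertical strips.

By Mellin inversion, the image of the measure $\Gamma\,du$ under $s=u^{\mathbf a}$ has an integrable density of bounded support, which is smooth for $s>0$ and polyhomogeneous at $s=0$. The Fourier transform of such a density has a complete expansion in terms $k^{-\mu}(\log k)^j$. ∎

## Appendix B. Propagation along Keller rays

### B.1 Limits of rays

A 1-Lipschitz path $\gamma$ in $\overline\Omega$ is a Keller ray if and only if the following holds. While $\gamma$ stays in a conical neighbourhood of a point $p$, the function $|\gamma(t)-q|^2-t^2$ is affine for every $q\in p+T_p$.

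Indeed, for $p'$ in that neighbourhood we have $p'-q\in T_{p'}$. Along a Keller ray, the derivative of $|\gamma-q|^2$ is therefore continuous at the breaks, and its second derivative is 2 elsewhere.

Conversely, take $q=p=\gamma(t_0)$. The condition gives $|\gamma(t)-p|=|t-t_0|$, so $\gamma$ is straight with unit speed on each side of $t_0$. The other choices of $q$ show that $\mathrm{pr}_p\gamma$ is affine.

The condition is preserved by uniform limits.

### B.2 The wave front set

A *wave* is a family $u(t)=U(t)\psi(h\Lambda)f$, where $f$ is tempered and supported in a fixed bounded set. The parameter $h$ may be restricted to a sequence.

Let $z$ be the coordinate along $T_p$. In the tangent cone at $p$, the operators $D_z$ and $\Lambda$ commute and $|D_z|\le\Lambda$. For $b\in C_c^\infty(T_p)$, the operator $b(D_z/\Lambda)$ therefore acts on waves. Since $\Lambda=-D_t$ on waves, it acts as a convolution in $(t,z)$ with a Schwartz kernel of width $h$. It is thus local up to negligible terms, and it makes sense near $p$ in the original domain.

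Define $W(u)$ as follows. A triple $(t,p,\zeta)$ with $\zeta\in T_p$ is not in $W(u)$ if $b(D_z/\Lambda)u$ is negligible near $(t,p)$ for some $b$ with $b(\zeta)\ne0$. This set has four properties.

**W1.** We have $|\zeta|\le1$ on $W(u)$. If no point of $W(u)$ lies over $(t,p)$, then $u$ is negligible near $(t,p)$. This follows from a partition of unity in $\zeta$.

**W2.** If $(t_n,p_n,\zeta_n)\in W(u)$, $(t_n,p_n)\to(t,p)$ and $\mathrm{pr}_p\zeta_n\to\zeta$, then $(t,p,\zeta)\in W(u)$. This follows from the definition, since $T_p\subset T_{p_n}$ for large $n$.

**W3.** If the conserved quantity $\langle u(t),u'(t)\rangle$ is not negligible, then $W(u)\cap W(u')$ has a point over every time $t$.

Otherwise, near each $(t,p)$ we can insert multipliers with disjoint supports in front of $u$ and $u'$. Two such multipliers separated by a smooth cutoff give a negligible operator. Averaging the pairing over nearby times, with a partition of unity in space, gives a contradiction.

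**W4.** Let $(t,x,\zeta)\in W(u)$, and suppose that the ball $B(x,2s)$ lies in a conical neighbourhood of $p$. Then $W(u)$ has a point over some $(t+s,x')$ with
$$
|x'-x|\le s,\qquad\mathrm{pr}_p(x'-x)=s\,\mathrm{pr}_p\zeta .
$$

To see this, work in the tangent cone at $p$ and take $b$ supported near $\mathrm{pr}_p\zeta$. By P1, the operator $U(-s)b(D_z/\Lambda)\psi(h\Lambda)$ moves supports by at most $s+o(1)$. After diagonalising the transverse Laplacian, it is a Fourier multiplier in $z$. Non-stationary phase shows that it moves supports in $z$ by $-s\operatorname{supp}b+o(1)$. If $u$ were negligible near all the points $(t+s,x')$ in question, then $b(D_z/\Lambda)u$ would be negligible near $(t,x)$ for $b$ of small support. This contradicts $(t,x,\zeta)\in W(u)$.

### B.3 Proof of Proposition 3.5

We first show that every point $(0,p,\zeta)\in W(u)$ has a predecessor. For small $\tau>0$ there is a unit vector $e$ such that
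$$
\mathrm{pr}_pe=\zeta,\qquad(-\tau,\,p-\tau e,\,e)\in W(u).\tag{B.1}
$$

By P1 we may work in the tangent cone at $p$. Take real $b_n$ supported within $1/n$ of $\zeta$, with $b_n(\zeta)=1$, and write $b_n$ also for the corresponding operator. Let $\tilde\psi=1$ on $\operatorname{supp}\psi$, and let $u_n$ be the wave with data
$$
u_n(0)=\tilde\psi(h\Lambda)\,b_n\,1_{B(p,1/n)}\,b_nu(0).
$$
Then $\langle u,u_n\rangle=\|1_{B(p,1/n)}b_nu(0)\|^2$ is not negligible. By W3 there is a point $(-\tau,p_n,\zeta_n)\in W(u)\cap W(u_n)$. By construction $\mathrm{pr}_p\zeta_n\to\zeta$. By P2, the set $W(u_n)$ lies over the shell $\big||x-p|-|t|\big|\le2/n$.

Pass to a subsequence for which $p_n\to p'$ and $\mathrm{pr}_{p'}\zeta_n\to\zeta'$. Then $|p'-p|=\tau$ and $\mathrm{pr}_p\zeta'=\zeta$, and W2 gives $(-\tau,p',\zeta')\in W(u)$. Put $e=(p-p')/\tau$, which lies in $T_{p'}$.

Apply W4 to $u_n$ in a conical neighbourhood of $p'$, with a small fixed $s$. In the limit we obtain a point $x'$ with
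$$
|x'-p'|\le s,\qquad|x'-p|=\tau-s,\qquad\mathrm{pr}_{p'}(x'-p')=s\zeta'.
$$
The first two conditions force $x'=p'+se$. Hence $\zeta'=e$, which proves (B.1).

Now fix a point of $W(u)$ over a time $t>0$. Consider the Keller rays ending there whose initial time is non-negative and whose initial point and projected direction belong to $W(u)$. By B.1 and W2, one of them has the least initial time. That time is 0, since otherwise (B.1) would extend the ray.

For $u=U(\cdot)F$, the part of $W(u)$ over time 0 lies in $\operatorname{supp}F\times\{\omega\}$. The first assertion of the proposition now follows from W1.

For the second, suppose that $\langle U(t_h)F,G\rangle$ is not negligible along a sequence with $t_h\to t\in J$. Apply W3 at time $t$ to $u$ and $U(\cdot-t_h)G$. This gives a point of $W(u)$ in $\{t\}\times\operatorname{supp}G\times\{\theta\}$, and hence a ray of the excluded kind. ∎

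## Appendix C. Proof of Lemma 3.7

We use multipliers of Morawetz's type. Suppose first that the obstacle is smooth and convex, with $p$ in its interior, and that the data are real and smooth with compact support in the exterior. Put
$$
V=ru,\qquad\partial_\pm=\partial_t\pm\partial_r,\qquad q=r^{-2}|\nabla_{S^2}V|^2 .
$$
The wave equation reads $\partial_+\partial_-V=r^{-2}\Delta_{S^2}V$. For functions $f=f(t+r)$ and $g=g(t-r)$, define
$$
M(t)=\int\big[f\,(\partial_+V)^2+g\,(\partial_-V)^2+(f+g)\,q\big]\,dr\,de .
$$
Multiply the equation by $2(f\partial_+V+g\partial_-V)$ and integrate. With $n$ the outward normal of the obstacle, this gives
$$
M'(t)=2\int\Big(f'+g'-\frac{f-g}r\Big)q\,dr\,de-\int_{\partial\Omega}(f-g)\,(e\cdot n)\,(\partial_nu)^2\,dS .
$$
By convexity, $e\cdot n\ge0$. Hence $M$ is non-increasing provided that $f\ge g$ and $r(f'+g')\le f-g$. For $t\ge0$, both conditions hold for each of the choices
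$$
f(s)=g(s)=s^2,\qquad\text{and}\qquad f(s)=s,\quad g(s)=\max(s,0).
$$

For $t\ge3R$ we have $t-r\ge1$ on $B$. Both choices then give $M(t)\ge2\|u_t(t)\|_{L^2(B)}^2$. With the first choice, $M(0)$ is bounded by a constant times the square of the right-hand side of (3.7). With the second,
$$
M(0)=\int r\big[(\partial_+V)^2+q\big]\,dr\,de ,
$$
which is bounded by a constant times the square of the right-hand side of (3.8).

Finally, take smooth convex obstacles decreasing to $\mathcal P$. For data in $C_c^\infty(\Omega)$, the solutions converge weakly in energy to the solution outside $\mathcal P$. The inequalities pass to the limit by lower semicontinuity, and they extend to all finite-energy data by density. ∎
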